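\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage}

\def\Z{{\mathbb Z}}
\def\ket#1{{|{#1}\rangle}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Subexponential quantum algorithms for the hidden subgroup problem
in symmetric and other non-solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that arbitrary hidden subgroups of the symmetric group $S_n$ can be
found by a quantum algorithm in time $2^{n+o(n)}=(n!)^{o(1)}$. More generally,
let $G$ be a black-box group whose non-Abelian composition factors are
alternating or of bounded order, and let $G'$ be its commutator subgroup. We
solve the hidden subgroup problem in $G$ in time $|G'|^{o(1)}$ times a
polynomial in the input size. The method also gives polynomial time algorithms
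for certain groups with a non-solvable commutator subgroup of superpolynomial
order.
\end{abstract}

\section{Introduction}

Several of the best known quantum algorithms solve instances of the
{\em hidden subgroup problem} (HSP). Its input is a finite group $G$ and an
oracle for a function $f$ on $G$ whose level sets are the left cosets of a
subgroup $H$, and its output is a generating set for $H$. For Abelian groups,
the methods of Simon \cite{Sim}, Shor \cite{Shor} and Kitaev \cite{Kit} solve
it in time polynomial in $\log|G|$. Ettinger, H{\o}yer and Knill \cite{EHK}
proved that polynomially many queries suffice in every group, but their
algorithm takes exponential time.

Ivanyos, Magniez and Santha \cite{IMS} studied the problem in black-box groups.
Besides finding hidden normal subgroups in many groups, they solved the HSP in
time polynomial in the $\mbox{input size}+|G'|$. They also treated groups with
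an elementary Abelian normal 2-subgroup whose factor group is small or cyclic.
Friedl, Ivanyos, Magniez, Santha and Sen \cite{FIMSS} obtained polynomial time
when $G'$ is smoothly solvable, for example solvable of bounded exponent and
bounded derived length. Nilpotent groups of class two were settled by Ivanyos,
Sanselme and Santha \cite{ISS}. Those of bounded class were settled by Imran
and Ivanyos \cite{II} for bounded primes, and very recently by Imran and Sands
\cite{ImSa} for all primes. Wherever these results on arbitrary hidden
subgroups allow a non-solvable part, that part is small enough to be listed.

A second line of work looks for {\em subexponential} algorithms, of running
time $|G|^{o(1)}$. Kuperberg \cite{Kup} solved the dihedral case in time
$2^{O(\sqrt{\log|G|})}$, and Regev \cite{Reg} gave a slightly slower algorithm
using polynomial space. In \cite{FIMSS}, Kuperberg's method is extended to a
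subexponential algorithm for all solvable groups. Much less is known for
non-solvable groups. Alagic, Moore and Russell \cite{AMR} considered the powers
$F^n$ of a fixed group $F$. In time $2^{O(\sqrt{n\log n})}$ they find a hidden
involution whose non-trivial coordinates are conjugate to a known element
$\mu$, provided that $\chi(\mu)=-\chi(1)$ for some character $\chi$ of $F$. A
non-Abelian simple group has no such character. For $S_n$, there are lower
bounds for measurements on few coset states \cite{HMRRS} and for sieves of
Kuperberg's type \cite{MRS}. To our knowledge, no subexponential algorithm has
been given for the HSP in $S_n$, or even in $A_5^n$.

Here we give such algorithms. We solve the HSP in every permutation group of
degree $n$ in time $2^{n+O(\sqrt n\log n)}$. In an arbitrary black-box group
with unique encoding, we solve it in time polynomial in the
$$\mbox{input size}+\beta(G)+2^{\sqrt{\log|G'|\,\log\log|G'|}}.$$
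The parameter $\beta(G)$ is a maximum over the non-Abelian composition factors
of $G$, where $A_m$ counts as $2^m$ and any other factor counts as its order.
Since $\beta(G)\leq|G'|$, this contains the bound of \cite{IMS}. It is
subexponential whenever the non-Abelian composition factors are alternating or
of bounded order. It is not subexponential for large simple groups of Lie type.
For dihedral groups it is slower than Kuperberg's algorithm, and for graph
isomorphism it does not compete with Babai's classical algorithm \cite{Bab}.

We work in the framework of \cite{FIMSS}. A group permutes a set of orthogonal
states, and from copies of two states one has to find a group element taking
the first to the second. The passage to a factor group by means of
superpositions over orbits is also due to \cite{FIMSS}, where it is carried out
for solvable groups. We carry it out for all groups, and we count separately
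the number of copies and the work per copy. In a group extension the numbers of
copies multiply, but the work per copy only adds up. We combine this with a
step from a subgroup of index $k$ which need not be normal. That step
multiplies the work by $\sqrt k$ but needs few additional copies, because, as
in \cite{EHK}, many candidates can be tested on the same copies. Alternating
the two steps reduces $S_n$ to $S_{n/2}\times S_{n/2}$ at a cost of about
$2^{n/2}$, and then handles the two factors for little more than the work
needed for one. A similar halving underlies the classical $2^{O(n)}$ algorithms
of Luks \cite{Luks} for explicitly given permutation group problems.

Section 2 fixes the model and quotes the results we need. Section 3 constructs
short subnormal series in black-box groups. Section 4 proves the two reduction
steps ({\bf Lemmas \ref{index} and \ref{extension}}) and treats groups of prime
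order. Section 5 solves the HSP in permutation groups ({\bf Theorem
\ref{perm}}), and Section 6 proves the general bound ({\bf Theorem
\ref{commutator}}). In Section 7 we combine it with \cite{FIMSS} and
\cite{ImSa}, so that a solvable normal subgroup of bounded exponent and derived
length, and a nilpotent factor group of bounded class, both come at polynomial
cost ({\bf Theorem \ref{general}}).

\section{Preliminaries}

We use the black-box groups of Babai and Szemer\'edi \cite{BS}, always with
unique encoding. Thus group elements are binary strings of a fixed length,
products and inverses are supplied by oracles, and groups are given by
generators. The {\em input size} is the total length of the given generators
plus the length of a value of $f$. Algorithms are uniform quantum circuits with
bounded error, and time is the number of gates and oracle calls. Measurements
inside a subroutine are understood to be deferred, so that the subroutine can
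be inverted. Logarithms are binary, and $\ket{C}$ denotes the uniform
superposition over a set $C$.

We treat two kinds of subroutines as exact: Fourier transforms over cyclic
groups, and the reversible evaluation of functions computable with bounded
error. Both can be implemented with error $\varepsilon$ at a cost polynomial in
$\log(1/\varepsilon)$. This convention therefore changes a running time $T$
only by a factor polynomial in $\log T$.

Let $\nu(G)$ be the least number such that every non-Abelian composition factor
of $G$ has a faithful permutation representation of degree at most $\nu(G)$.
For a non-Abelian simple group $S$, put $\beta(S)=2^m$ if $S\cong A_m$, and
$\beta(S)=|S|$ if $S$ is not alternating. Let $\beta(G)$ be the maximum of
$\beta(S)$ over the non-Abelian composition factors of $G$. Both parameters are
$1$ for solvable groups, and neither increases when we pass to a subnormal
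subgroup or a factor group. As $2^m\leq m!/2$ for $m\geq5$, we have
$\nu(G)\leq\beta(G)\leq|G'|$. We also put
$$E(M)=2^{\sqrt{\log M\,\log\log M}}\quad\mbox{for }M\geq4,$$
and $E(M)=1$ for $M<4$.

We quote three results. The first one rests on the algorithms of Beals and
Babai \cite{BB}.

\begin{theorem}[\cite{IMS}, Theorem 6]\label{ims}
Let $G$ be a black-box group with unique encoding. In quantum time polynomial
in the $\mbox{input size}+\nu(G)$ one can compute the order and a composition
series of $G$, test membership in $G$, and express a member of $G$ by a
straight line program in the given generators.
\end{theorem}

\begin{theorem}[\cite{IMS}, Lemma 9]\label{abelian}
Let $A$ be a direct product of finite cyclic groups of known orders, and let
$B\leq A$. Suppose that an oracle maps $\ket a\ket0$ to $\ket a\ket{v(a)}$,
where the unit vectors $\ket{v(a)}$ are equal within a coset of $B$ and
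orthogonal for different cosets. Then generators for $B$ can be found in
quantum polynomial time.
\end{theorem}

\begin{theorem}[Grover \cite{Gro}; Boyer et al.\ \cite{BBHT}]\label{grover}
Let $k\geq2$, and suppose that a controlled oracle changes the sign of $\ket j$
exactly for the $j$ in a non-empty set $J\subseteq\{0,\ldots,k-1\}$. Then an
element of $J$ can be found with probability at least $9/10$, using
$O(\sqrt k)$ oracle calls and $O(\sqrt k\log k)$ other gates and Fourier
transforms.
\end{theorem}

\section{Short subnormal series}

Every factor of a subnormal series will increase the number of copies used by
our algorithms, and a composition series has too many factors. We therefore
merge the small ones.

\begin{lemma}\label{series}
Let $G$ be a black-box group with unique encoding, and let $N\leq K$ be normal
subgroups given by generators. Let $b\geq1$ be an integer. In quantum time
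polynomial in the $\mbox{input size}+\nu(G)+2^b$ one can find a series
$$K=K_0\rhd K_1\rhd\ldots\rhd K_r=N,\qquad r\leq\frac{2\log|K/N|}{b}+1,$$
in which every factor is simple or has order at most $2^{2b}$.
\end{lemma}

\begin{proof}
Let $P$ be the last term constructed. If $|P/N|\leq2^{2b}$, we append $N$ and
stop. Otherwise we find subgroups $P\unrhd M\rhd D\geq N$ such that
$|P:M|<2^b\leq|P:D|$ and $M/D$ is simple or of order at most $2^{2b}$. We
append $M$ (if $M\neq P$) and $D$. Such a round adds at most two factors and
divides the order by at least $2^b$, which gives the bound on $r$.

During a round we maintain a normal subgroup $M\geq N$ of $P$ of index less
than $2^b$, starting with $M=P$. Note that $M\neq N$. Compute a composition
series $M=M_0\rhd M_1\rhd\ldots$, and let $L$ be the first of the groups $M_iN$
which differs from $M$. Then $L\lhd M$ and $M/L$ is simple. If $|M:L|\geq2^b$,
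take $D=L$.

Otherwise, starting from $M$, intersect with the $P$-conjugates of $L$ one at a
time. All these intersections are normal in $M$ and contain $N$, and each step
multiplies the index by less than $2^b$. If the index in $P$ reaches $2^b$, let
$D$ be the first intersection for which it does. Then $|P:D|<2^{2b}$. If it
never does, the full intersection is normal in $P$, has index less than $2^b$,
and is smaller than $M$. We take it as the new $M$ and repeat. This happens at
most $b$ times.

All these groups are subnormal in $G$, so Theorem~\ref{ims} provides their
orders and membership tests. There are at most $|P:M|$ conjugates of $L$, and
we obtain them by listing a transversal of $M$ in $P$. Each intersection has
index less than $2^{2b}$ in $M$ and has a membership test. Hence we can list
its Schreier generators, and then reduce their number to a multiple of the
encoding length by the Monte Carlo algorithm of \cite{BCFLS}.
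\end{proof}

A {\em numbering} of a group $Q$ is a bijection with $\{0,\ldots,|Q|-1\}$. For
$\Z_p$, $A_m$ and $S_m$ we use the natural or the lexicographic order.

\begin{lemma}\label{numbering}
For the series of Lemma~\ref{series}, the groups $K_i/N$ and $Q_i=K_{i-1}/K_i$
can be numbered so that the following maps are computable in quantum time
polynomial in the $\mbox{input size}+\beta(G)+2^b$: products and inverses, the
inclusions $K_i/N\to K_{i-1}/N$, and the natural maps $K_{i-1}/N\to Q_i$ and
$K\to K/N$ together with a section of each. Factors of prime order are
identified with $\Z_p$, and alternating factors of degree $m\geq9$ with $A_m$.
\end{lemma}

\begin{proof}
We first construct the natural map $\pi_i:K_{i-1}\to Q_i$ and a section
$\sigma_i$ of it. If $|Q_i|=p$ is prime, fix $z\in K_{i-1}\setminus K_i$ and
put $\sigma_i(a)=z^a$. To compute $\pi_i(g)$, express $g$ by a straight line
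program in $z$ and the generators of $K_i$. Evaluate this program in $\Z_p$,
with $1$ for $z$ and $0$ for the other generators.

A simple group of order $m!/2$ with $m\geq9$ is isomorphic to $A_m$
\cite{KLST}. Given $m$ and a black-box group isomorphic to $A_m$, the Las Vegas
algorithm of \cite{BLNPS} constructs in polynomial time an isomorphism which
can be evaluated efficiently in both directions. We apply it to $Q_i$, with
membership in $K_i$ as the identity test.

Every other factor has order $O(2^{2b}+\beta(G))$. For such a factor we list a
transversal, and compute $\pi_i$ by membership tests.

An element of $K_i/N$ has a unique representative of the form
$\sigma_{i+1}(q_{i+1})\cdots\sigma_r(q_r)$. From any representative $g$ we find
$q_{i+1}=\pi_{i+1}(g)$, and continue with $\sigma_{i+1}(q_{i+1})^{-1}g$. We
number the tuples $(q_{i+1},\ldots,q_r)$ lexicographically. All the required
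maps are computed by passing to representatives and back.
\end{proof}

Taking $K=G$ and $b=1$, we get a unique encoding of any factor group $G/N$. For
$N=1$ the numbering can be evaluated in both directions, so we can also prepare
the state $\ket G$. Both take time polynomial in the
$\mbox{input size}+\beta(G)$.

\section{Quantum transporters}

Let $K$ be a numbered group. The content of a register for elements of $K$ is
read modulo $|K|$. Following \cite{FIMSS}, an {\em action} of $K$ consists of a
finite set $X$ on which $K$ acts from the left, orthonormal states $\ket x$ for
$x\in X$, and an oracle $U$ such that $U\ket g\ket x=\ket g\ket{gx}$.

We consider circuits with a workspace and a number of {\em state registers},
each of which initially holds one of the states $\ket x$. A {\em step} is one
of the following:
\begin{enumerate}
\item[(a)] an elementary gate or a cyclic Fourier transform on the workspace,
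\item[(b)] a swap of two state registers, controlled by a workspace qubit,
\item[(c)] a call to $U$ or $U^{-1}$,
\item[(d)] a reversible group operation on the workspace.
\end{enumerate}
The group operations are controlled copying, product and inverse in $K$ and in
the subgroups and factor groups used in the construction, the inclusion of a
subgroup, and the computation of a coset representative from the number of the
coset. We will account for their cost when we apply the results of this
section.

For $t,w\geq1$, a {\em $(t,w)$-transporter} for $K$ is a circuit which receives
at most $t$ copies of each of two states $\ket x,\ket y$, makes at most $tw$
steps, and outputs an element $g\in K$. We require that for every action, and
whenever $y\in Kx$, we have $gx=y$ with probability at least $1/2$. The circuit
does not depend on the action. The trivial group has a $(1,1)$-transporter. In
the rest of this section $|K|\geq2$, we write $\lambda=\log|K|$, and all
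implied constants are absolute.

\subsection{Error reduction and stabilizers}

\begin{lemma}\label{amplify}
Suppose that $K$ has a $(t,w)$-transporter. For every integer $R\geq1$ there is
a circuit $V_R$, using $O(R^2t)$ copies and $O(R^2tw)$ steps, with the
following property. For all $x,y\in X$, with probability at least $1-2^{-R}$,
it outputs some $g$ with $gx=y$ if $y\in Kx$, and the symbol $\bot$ otherwise.
\end{lemma}

\begin{proof}
Run the transporter $R+1$ times on separate copies. Check each candidate $g$ by
$2R+2$ swap tests \cite{BCWW} on fresh copies of $\ket{gx}$ and $\ket y$.
Output the first candidate which passes all its tests, or $\bot$ if there is
none. Equal states always pass a swap test, and orthogonal states pass with
probability $1/2$. So the error probability is at most
$2^{-R-1}+(R+1)2^{-2R-2}\leq2^{-R}$.
\end{proof}

\begin{lemma}\label{stabilizer}
Suppose that $K$ has a $(t,w)$-transporter. Then generators for the stabilizer
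$K_x$ can be found with probability at least $99/100$ from $O(\lambda^3t)$
copies of $\ket x$, in $O(\lambda^3tw)$ steps.
\end{lemma}

\begin{proof}
Choose $g\in K$ uniformly, put $y=gx$, and let $h$ be the output of $V_R$ on
copies of $\ket x$ and $\ket y$. Given $y$, the element $g$ is uniform in a
left coset of $K_x$. It is also independent of $h$, because the input of $V_R$
depends only on $x$ and $y$. Hence, when $V_R$ succeeds, $h^{-1}g$ is a uniform
element of $K_x$. With high probability $O(\lambda)$ such elements generate
$K_x$, and $R=O(\lambda)$ makes it unlikely that any of the runs fails.
\end{proof}

\subsection{Arbitrary subgroup}

\begin{lemma}\label{index}
Suppose that a subgroup $A$ of index $k$ in $K$ has a $(t,w)$-transporter. Then
$K$ has an $(O(\lambda^2t),\,O(\sqrt k\,w))$-transporter.
\end{lemma}

\begin{proof}
We may assume that $k\geq2$. Let $u_0,\ldots,u_{k-1}$ represent the left cosets
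of $A$, and let $J=\{j:u_j^{-1}y\in Ax\}$. If $y\in Kx$, then $J$ is not empty.
Let $V$ be the circuit $V_R$ for $A$, with $R=\lceil\lambda\rceil+C$ for a
sufficiently large constant $C$. Let $\ket\Psi$ consist of as many copies of
$\ket x$ and $\ket y$ as $V$ needs, together with a clean workspace.

Define a circuit $W$ on $\ket j\ket\Psi$ as follows. Apply $u_j^{-1}$ to the
copies of $\ket y$, run $V$, and change the sign if the output is not $\bot$.
Then run $V^{-1}$ and apply $u_j$. The part of the state in which $V$ answers
incorrectly has norm at most $2^{-R/2}$. Therefore
$$W\ket j\ket\Psi=\ket j\bigl(\pm\ket\Psi+\ket{e_j}\bigr),
\qquad\|e_j\|\leq2\cdot2^{-R/2},$$
with the minus sign exactly for $j\in J$. The error terms $\ket j\ket{e_j}$ are
orthogonal, so the same bound holds for any superposition of the $\ket j$. A
controlled version of $W$ is obtained by controlling the sign change.

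Run the algorithm of Theorem~\ref{grover} with $W$ as its oracle, using the
{\em same} registers for $\ket\Psi$ in all calls. With the ideal oracle these
registers stay in the state $\ket\Psi$. Replacing the calls one at a time, we
see that the final state differs from the ideal one by $O(\sqrt k\,2^{-R/2})$
in norm. This is at most $1/100$, since $k\leq2^\lambda$. Thus we obtain some
$j\in J$ with probability at least $9/10-1/50$. A further run of $V$, on fresh
copies, gives $a\in A$ with $ax=u_j^{-1}y$ except with probability $2^{-R}$. We
output $u_ja$.

We have used copies for two runs of $V$, and $O(\sqrt k\,\lambda^2tw)$ steps.
\end{proof}

The case $A=1$ is an exhaustive search on few copies.

\begin{corollary}\label{brute}
Every group $K$ has an $(O(\lambda^2),\,O(\sqrt{|K|}))$-transporter.
\end{corollary}

\subsection{Normal subgroup}

For an orbit $\Omega\subseteq X$ of a group $N$ and an integer $s\geq1$, put
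$$\ket\Omega_s=|\Omega|^{-1/2}\sum_{z\in\Omega}\ket z^{\otimes s}.$$
These are the orbit superpositions of \cite{FIMSS}. The following way of
preparing them makes no assumption on the structure of $N$. It neither computes
stabilizers nor needs the transporter to return a canonical element.

\begin{lemma}\label{orbit}
Suppose that $N$ has a $(t,w)$-transporter. Let $0<\delta<1$ and
$R=\lceil\log(4|N|/\delta^2)\rceil$. For some $s=O(R^2t)$ there is a circuit of
$O(R^2tw)$ steps which, for every $x\in X$, maps $\ket0\ket x^{\otimes2s}\ket0$
to a state within distance $\delta$ of
$\ket{N_x}\,\ket x^{\otimes s}\,\ket{Nx}_s\,\ket0$.
\end{lemma}

\begin{proof}
Let $V$ be the circuit $V_R$ for $N$, and let $s$ be the number of copies of
each state that it uses. Prepare $\ket N$ in the first register, and let this
register act on the last $s$ copies of $\ket x$. With $C_z=\{g\in N:gx=z\}$,
the result is
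$$|Nx|^{-1/2}\sum_{z\in Nx}\ket{C_z}\ket{\Psi_z},\qquad
\mbox{where }\ket{\Psi_z}=\ket x^{\otimes s}\ket z^{\otimes s}\ket0.$$
Run $V$ on $\ket{\Psi_z}$. If its output register holds $h\neq\bot$, multiply
the first register from the left by $h^{-1}$. Then run $V^{-1}$.

Write $V\ket{\Psi_z}=\ket{\phi_z}+\ket{\eta_z}$, where $\ket{\phi_z}$ is the
part whose output lies in $C_z$. Then $\|\eta_z\|\leq2^{-R/2}$. For every
$h\in C_z$ we have $h^{-1}C_z=N_x$, so the multiplication maps
$\ket{C_z}\ket{\phi_z}$ to $\ket{N_x}\ket{\phi_z}$. The three operations
together therefore map $\ket{C_z}\ket{\Psi_z}$ to within $2\cdot2^{-R/2}$ of
$\ket{N_x}\ket{\Psi_z}$. By the triangle inequality, the total error is at most
$2\sqrt{|N|}\,2^{-R/2}\leq\delta$.
\end{proof}

The other registers of the target state are not entangled with $\ket{Nx}_s$, so
they can simply be set aside.

\begin{lemma}\label{extension}
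Let $N\unlhd K$. Suppose that $N$ has a $(t_1,w_1)$-transporter and that $K/N$
has a $(t_2,w_2)$-transporter. Then $K$ has an
$(O(\lambda^2t_1t_2),\,O(w_1+w_2))$-transporter.
\end{lemma}

\begin{proof}
By Corollary~\ref{brute}, $K/N$ has an $(O(|K|),1)$-transporter, so we may
assume that $t_2=O(|K|)$. Let $\overline V$ be the circuit $V_4$ for $K/N$. It
uses $t'=O(t_2)$ copies of each state and $O(t_2w_2)$ steps. Apply
Lemma~\ref{orbit} to $N$ with $\delta=1/(100t')$. Then $R=O(\lambda)$ and
$s=O(\lambda^2t_1)$.

The states $\ket\Omega_s$, where $\Omega$ runs over the $N$-orbits in $X$, are
orthonormal. As $N$ is normal, applying $g\in K$ to all $s$ registers maps
$\ket{Nz}_s$ to $\ket{Ngz}_s$, and this depends only on $gN$. Thus we have an
action of $K/N$ whose state registers are blocks of $s$ original registers. Its
oracle computes a representative of the given coset, calls $U$ on each register
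of the block, and erases the representative. Every step for this action takes
$O(s)$ steps for the original one.

Let $y\in Kx$. Prepare $t'$ copies of each of $\ket{Nx}_s$ and $\ket{Ny}_s$,
with total error at most $2t'\delta=1/50$, and run $\overline V$ on them. With
probability at least $1-1/16-1/25$, the representative $g$ of the resulting
coset satisfies $Ngx=Ny$. Now run the circuit $V_4$ for $N$ on fresh copies of
$\ket{gx}$ and $\ket y$. With probability at least $15/16$ it returns $h\in N$
with $hgx=y$. We output $hg$, which is correct with probability more than
$1/2$.

The number of copies is $O(t's)=O(\lambda^2t_1t_2)$. The preparations and the
last run take $O(t_2\cdot\lambda^2t_1w_1)$ steps, and $\overline V$ takes
$O(t_2w_2\cdot\lambda^2t_1)$ steps.
\end{proof}

From now on, $c_0\geq1$ denotes a common bound for the implied constants in
Lemma~\ref{index}, Corollary~\ref{brute} and Lemma~\ref{extension}.

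\subsection{Groups of prime order}

For $\Z_p$ we need a trade-off between copies and work. It is essentially the
one underlying Regev's variant \cite{Reg} of Kuperberg's sieve \cite{Kup},
which was extended to all moduli by Childs, Jao and Soukharev \cite{CJS}. We
include a proof in the form needed here.

\begin{lemma}\label{cyclic}
For every prime $p$ and every integer $b\geq8$, the group $\Z_p$ has a
$(t,w)$-transporter with $t=b^{O(1+(\log p)/b)}\log^2p$ and
$w=2^{O(b)}(\log p)^{O(1)}$.
\end{lemma}

\begin{proof}
If $\Z_p$ fixes $x$, every output is correct. Otherwise the images $x_a$ of $x$
under the elements $a\in\Z_p$ are distinct, and we look for the $\theta$ with
$y=x_\theta$. Let $\omega=e^{2\pi i/p}$, and call
$\ket{\psi_k}=(\ket0+\omega^{k\theta}\ket1)/\sqrt2$ the qubit with {\em label}
$k\in\Z_p$.

We first produce qubits with random labels. Prepare
$(\ket0\ket x\ket y+\ket1\ket y\ket x)/\sqrt2$ and a uniform superposition of
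the $a\in\Z_p$. Apply $a$ to the first state register and $-a$ to the second.
In terms of the orthonormal states $\ket{e_a}=\ket{x_a}\ket{x_{\theta-a}}$,
this gives
$$\frac1{\sqrt{2p}}\sum_a\ket a\bigl(\ket0\ket{e_a}+\ket1\ket{e_{a+\theta}}\bigr).$$
The Fourier transform $\ket a\mapsto p^{-1/2}\sum_k\omega^{-ak}\ket k$ turns it
into $p^{-1}\sum_k\ket k\ket{\psi_k}\sum_a\omega^{-ak}\ket{e_a}$. Hence one
copy of $\ket x$ and one of $\ket y$ yield a qubit with a known, uniformly
random label.

Next we describe how to merge $b$ qubits with labels
$\kappa=(\kappa_1,\ldots,\kappa_b)$, to which non-negative integer {\em tags}
$v=(v_1,\ldots,v_b)$ have been attached. Their joint state is
$2^{-b/2}\sum_{z\in\{0,1\}^b}\omega^{\theta\,z\cdot\kappa}\ket z$. Sort the
strings $z$ by the value of $z\cdot v$, breaking ties lexicographically. Pair
the first string with the second, the third with the fourth, and so on. Replace
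$z$ by its rank, counted from $0$, and measure all bits of the rank except the
last. The observed pair $(z,z')$ is uniformly distributed, whatever the labels
are. The remaining qubit has label $(z'-z)\cdot\kappa$, and we give it the tag
$(z'-z)\cdot v\geq0$. The tags of the $2^{b-1}$ pairs add up to at most
$\sum_iv_i$. So the expected new tag is at most $2^{1-b}\sum_iv_i$.

Now let $c\in\Z_p$ be a prescribed label. Put $d=\lceil2\log(2p)/b\rceil$ and
$q=b^d$. A {\em trial} produces $q$ qubits with random labels $k_1,\ldots,k_q$
and chooses a uniformly random index $j$. The $i$th qubit gets the tag
$u_i\in\{0,\ldots,p-1\}$, where $u_j\equiv k_j-c$ and $u_i\equiv k_i$ for
$i\neq j$. The vector $u$ is uniformly distributed and independent of $j$. We
merge the qubits along a complete $b$-ary tree of depth $d$. Since
$b2^{1-b}\leq2^{-b/2}$ for $b\geq8$, the expected final tag is at most
$2^{-bd/2}p\leq1/2$. So the final tag is $0$ with probability at least $1/2$.

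By induction along the tree, the final label and tag are
$\sum_i\epsilon_ik_i$ and $\sum_i\epsilon_iu_i$ for some non-zero vector
$\epsilon\in\{0,1,-1\}^q$. The pairings depend only on the tags, and the
measurement outcomes are uniform. Hence $(u,\epsilon)$ is independent of $j$.
With probability at least $1/(2q)$, therefore, the final tag is $0$ and
$\epsilon_j\neq0$. In that case the label is $\epsilon_jc=\pm c$. A NOT gate
turns $\ket{\psi_{-c}}$ into $\ket{\psi_c}$ up to a global phase. We can
recognize a successful trial because all labels are known.

Let $l=\lceil\log p\rceil+2$. For each of $c=1,2,4,\ldots,2^{l-1}$ modulo $p$,
make $2q(l+3)$ trials. Except with probability $le^{-l-3}<1/20$, we obtain all
$l$ qubits, and their joint state is
$2^{-l/2}\sum_{0\leq a<2^l}\omega^{a\theta}\ket a$. The inverse Fourier
transform modulo $2^l$ then gives $\theta/p$ modulo $1$ to within $2^{-l}$,
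with probability at least $8/\pi^2$ \cite{BHMT}. This determines $\theta$.

We have used $O(q^2l^2)$ copies, and $d=O(1+(\log p)/b)$. There are fewer
merges than copies. All tags are at most $qp$, so a merge takes
$2^{O(b)}(\log p)^{O(1)}$ steps. The remaining work per copy is within the same
bound.
\end{proof}

\section{Permutation groups}

We now apply Lemmas~\ref{index} and~\ref{extension} in turn.

\begin{lemma}\label{alternating}
For integers $4\leq a\leq m$, the group $A_m$ has a $(t,w)$-transporter with
$$t=m^{O(m/a)}\qquad\mbox{and}\qquad w=2^m\sqrt{a!}\;m^{O(1)}.$$
Its group operations take time polynomial in $m$.
\end{lemma}

\begin{proof}
We construct a $(t(k),w(k))$-transporter for $A_k$ recursively, for
$2\leq k\leq m$. The logarithm of the order of every group involved is at most
$m^2$. For $k\leq a$ we use Corollary~\ref{brute}, which gives
$t(k)\leq c_0m^4$ and $w(k)\leq c_0\sqrt{a!}$.

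For $k>a$, let $k_1=\lceil k/2\rceil$ and $k_2=\lfloor k/2\rfloor\geq2$. Apply
Lemma~\ref{extension} to $A_{k_1}\times A_{k_2}$ and its normal subgroup
$A_{k_1}$. The index of this product in $A_k$ is $2\binom k{k_1}\leq2^k$, so
Lemma~\ref{index} gives
$$t(k)\leq c_0^2m^8\,t(k_1)\,t(k_2),\qquad
w(k)\leq c_0^2\,2^{k/2}\bigl(w(k_1)+w(k_2)\bigr).$$
A left coset of the product is specified by the image of $\{1,\ldots,k_1\}$ and
one parity bit. Hence the cosets can be numbered, and representatives computed,
in polynomial time.

Every leaf of the recursion tree has degree at least $a/2$. The tree therefore
has fewer than $4m/a$ nodes, and $t(m)\leq(c_0^2m^8)^{4m/a}$. Its depth is at
most $\log m$, and a node at depth $i$ has degree at most $m/2^i+1$. Along any
path from the root, the factors $2^{k/2}$ of the inner nodes thus have product
at most $2^m\sqrt m$. It follows that
$w(m)\leq(2c_0^2)^{\log m}\cdot2^m\sqrt m\cdot c_0\sqrt{a!}$.
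\end{proof}

We turn the HSP into a stabilizer problem as in \cite{FIMSS}. If $f$ hides $H$
in $G$, put
$$\ket{f_g}=|G|^{-1/2}\sum_{z\in G}\ket{zg^{-1}}\ket{f(z)}.$$
The inner product of $\ket{f_g}$ and $\ket{f_{g'}}$ is the proportion of
$z\in G$ with $f(zg)=f(zg')$. It is $1$ if $gH=g'H$, and $0$ otherwise.
Multiplying the first register from the right by $h^{-1}$ maps $\ket{f_g}$ to
$\ket{f_{hg}}$. So these states realize the action of $G$ on the left cosets of
$H$, which we call the {\em coset action}. The stabilizer of $\ket{f_1}$ is
$H$, and a copy of $\ket{f_1}$ is obtained from $\ket G$ with one query.

\begin{theorem}\label{perm}
Let $G\leq S_n$ be given by generators, and let the values of the hiding
function have length polynomial in $n$. The hidden subgroup problem in $G$ can
be solved by a quantum algorithm in time $2^{n+O(\sqrt n\log n)}$, with
$2^{O(\sqrt n\log n)}$ queries.
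\end{theorem}

\begin{proof}
The definition of $\ket{f_g}$ makes sense for every $g\in S_n$. If
$gG\neq g'G$, then the first registers of $\ket{f_g}$ and $\ket{f_{g'}}$ have
disjoint supports. Hence we get an action of $S_n$ on orthonormal states, in
which the stabilizer of $\ket{f_1}$ is still $H$. A chain of point stabilizers
of $G$ gives a numbering of $G$ which is computable in both directions in
polynomial time \cite{Ser}. So $\ket G$ can be prepared in polynomial time.

We may assume that $n\geq16$. Apply Lemma~\ref{alternating} with $m=n$ and
$a=\lceil\sqrt n\rceil$, and then Lemma~\ref{index} to $A_n<S_n$. We obtain a
transporter for $S_n$ with $t=2^{O(\sqrt n\log n)}$ and
$w=2^{n+O(\sqrt n\log n)}$, each step of which takes polynomial time.
Lemma~\ref{stabilizer} now finds $H$.
\end{proof}

The same bounds hold for the hidden shift problem in $S_n$. There we are given
injective functions $f$ and $f'$ with $f'(z)=f(zu)$ for all $z$, and we have to
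find $u$. The two oracles provide copies of $\ket{f_1}$ and $\ket{f_u}$, and
the transporter returns $u$.

\section{Groups with arbitrary commutator subgroups}

We first assemble a transporter along a short subnormal series.

\begin{lemma}\label{assemble}
Let $G$ be a black-box group with unique encoding, and let $N\leq K$ be normal
subgroups given by generators. Then $K/N$ has a $(t,w)$-transporter with
$$t=E(|K/N|)^{O(1)}+O(1)\qquad\mbox{and}\qquad
w=\beta(G)\,E(|K/N|)^{O(1)}+O(1).$$
It can be constructed, and its workspace operations performed, in quantum time
polynomial in the $\mbox{input size}+\beta(G)+E(|K/N|)$.
\end{lemma}

\begin{proof}
Let $\lambda=\log|K/N|$. If $\lambda<32$, we use Corollary~\ref{brute}.
Otherwise put $b=\lceil\sqrt{\lambda\log\lambda}\,\rceil$, so that
$13\leq b\leq\lambda$. Take the series and the numberings of
Lemmas~\ref{series} and~\ref{numbering}. There are $r=O(\lambda/b)$ factors
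$Q_i$, and the numbers $\lambda_i=\log|Q_i|$ add up to $\lambda$. We claim that
each $Q_i$ has a transporter with
$$t_i=\lambda^{O(1+\lambda_i/b)}\qquad\mbox{and}\qquad w_i=2^{O(b)}\beta(G).$$

If $|Q_i|\leq2^{2b}$, or if $Q_i$ is a non-Abelian simple group which is not
alternating, this follows from Corollary~\ref{brute}. If $Q_i$ has prime order,
it follows from Lemma~\ref{cyclic}. In the remaining case $Q_i=A_m$ and
$m!/2>2^{2b}$, so that $m\geq9$. Let $a=\lceil b/\log b\rceil\geq4$. Then
$a!\leq b^a\leq2^{2b}$, and in particular $a<m$. From $m^2\geq m\log m>2b$ we
get $\log b\leq2\log m$, and hence
$$m/a\leq2m(\log m)/b=O(\lambda_i/b).$$
Since $m\leq\lambda$ and $2^m\leq\beta(G)$, Lemma~\ref{alternating} proves the
claim.

Now apply Lemma~\ref{extension} successively to $K_{r-2}/N,\ldots,K_0/N$. This
gives a transporter for $K/N$ with
$$t\leq(c_0\lambda^2)^r\prod_it_i=\lambda^{O(\lambda/b)}=2^{O(b)},\qquad
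w\leq c_0^r\sum_iw_i=2^{O(b)}\beta(G).$$
Its group operations are those of Lemmas~\ref{numbering}
and~\ref{alternating}, and the moduli of its Fourier transforms have
$O(\lambda)$ bits. Finally, $2^b\leq2E(|K/N|)$.
\end{proof}

The next theorem replaces the term $|G'|$ in Theorem 11 of \cite{IMS} by
$\beta(G)+E(|G'|)$. As in that paper, we recover $H$ from $H\cap G'$ and $HG'$.
The transporter takes the place of the enumeration of $G'$.

\begin{theorem}\label{commutator}
For black-box groups $G$ with unique encoding, there is a quantum algorithm
which finds an arbitrary hidden subgroup in time polynomial in the
$\mbox{input size}+\beta(G)+E(|G'|)$.
\end{theorem}

\begin{proof}
Compute generators for $K=G'$ by the normal closure algorithm of \cite{BCFLS}.
Construct a transporter for $K$ by Lemma~\ref{assemble}, with $N=1$. We use it
for the coset action, restricted to $K$. Copies of $\ket{f_1}$ are available by
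the remark at the end of Section 3. The algorithm has three stages.

In the first stage, Lemma~\ref{stabilizer} gives generators for the stabilizer
of $\ket{f_1}$ in $K$, which is $H\cap K$.

In the second stage we compute $HK$. Let $\ket v$ be the target state of
Lemma~\ref{orbit} for the group $K$ and the state $\ket{f_1}$. We take $\delta$
exponentially small in the input size, which costs only a polynomial factor.
For $g\in G$, let $\ket{v(g)}$ be obtained from $\ket v$ by applying $g$ to the
$s$ registers of the orbit superposition. These registers then hold the
superposition for the $K$-orbit of $gH$, and the other registers do not depend
on $g$. This orbit consists of the cosets of $H$ contained in $KgH=gHK$. Hence
\begin{equation}\label{hide}
\langle v(g)|v(g')\rangle=
\begin{cases}1&\mbox{if }gHK=g'HK,\\0&\mbox{otherwise.}\end{cases}
\end{equation}
Compute the orders $o_1,\ldots,o_k$ of the generators $g_1,\ldots,g_k$ of $G$.
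For $a$ in $A=\Z_{o_1}\times\cdots\times\Z_{o_k}$, put
$g(a)=g_1^{a_1}\cdots g_k^{a_k}$. As $G/K$ is Abelian, $a\mapsto g(a)K$ is a
homomorphism onto $G/K$. By (\ref{hide}), the states $\ket{v(g(a))}$ satisfy
the hypothesis of Theorem~\ref{abelian} for the preimage $B$ of $HK/K$. That
algorithm makes polynomially many calls, so the errors in preparing $\ket v$
are negligible. The elements $g(a)$, where $a$ runs over the generators found
for $B$, generate $HK$ modulo $K$.

In the third stage we lift these generators to $H$. If $g\in HK=KH$, then
$\ket{f_1}$ and $\ket{f_g}$ lie in the same $K$-orbit. With exponentially small
error, Lemma~\ref{amplify} gives $u\in K$ such that $uH=gH$. Then $u^{-1}g$
lies in $H$ and is congruent to $g$ modulo $K$. Let $H_1\leq H$ be generated by
these elements and by $H\cap K$. We have $H_1\cap K=H\cap K$ and $H_1K=HK$.
Therefore $|H_1|=|H|$, and $H_1=H$.
\end{proof}

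\begin{corollary}
Let $G$ be a black-box group with unique encoding.
\begin{enumerate}
\item[(i)] If every non-Abelian composition factor of $G$ is alternating or of
bounded order, then the HSP in $G$ can be solved in quantum time
$|G'|^{o(1)}$ times a polynomial in the input size.
\item[(ii)] For every fixed finite group $F$, the HSP in $F^n$ can be solved in
quantum time $2^{O(\sqrt{n\log n})}$.
\item[(iii)] If the input size is $n$, $\beta(G)=n^{O(1)}$ and
$|G'|=n^{O(\log n/\log\log n)}$, then the HSP in $G$ can be solved in quantum
polynomial time.
\end{enumerate}
\end{corollary}

\begin{proof}
If $A_m$ is a non-Abelian composition factor, then $m!/2\leq|G'|$, and so
$2^m=|G'|^{O(1/\log\log|G'|)}$. This gives (i). In (ii), $\beta(F^n)$ is a
constant and $\log|F^n|=O(n)$. In (iii), we have
$\log|G'|\,\log\log|G'|=O(\log^2n)$.
\end{proof}

Part (ii) attains the running time of \cite{AMR} with no condition on $F$ or on
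the hidden subgroup. Part (iii) applies, for example, when $G'\cong A_m$ with
$m=\Theta(\log n)$, or when $G'\cong A_5^k$ with
$k=\Theta(\log^2n/\log\log n)$. These groups are neither solvable nor of
polynomial order.

\section{Groups with a large solvable normal subgroup of bounded exponent}

Let $\gamma_1(G)=G$ and $\gamma_{i+1}(G)=[\gamma_i(G),G]$ be the terms of the
lower central series, so that $\gamma_2(G)=G'$. The following two results allow
us to confine the subexponential cost to a middle section of $G$.

\begin{theorem}[Friedl et al.\ \cite{FIMSS}]\label{fimss}
Let $N$ be a solvable black-box group with unique encoding, whose exponent and
derived length are bounded by constants. Given an action of $N$ and
polynomially many copies of $\ket x$ and $\ket y$, a polynomial time quantum
algorithm finds $g\in N$ with $gx=y$, or reports that there is none.
\end{theorem}

\begin{theorem}[Imran and Sands \cite{ImSa}, Theorem 1.1, with bounded error]
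\label{imsa}
Let $Q$ be a nilpotent black-box group of bounded class with unique encoding,
and suppose that the primes dividing $|Q|$ are known. Suppose that we can apply
a unitary, and its inverse, which prepares
$|Q|^{-1/2}\sum_{q\in Q}\ket q\ket{v(q)}$. Here the unit vectors $\ket{v(q)}$
are equal within a left coset of a subgroup $B$ and orthogonal for different
cosets. Then generators for $B$ can be found in quantum polynomial time.
\end{theorem}

\begin{theorem}\label{general}
Fix positive integers $c$, $d$ and $e$. Let $G$ be a black-box group with
unique encoding. Let $N$ be a solvable normal subgroup, given by generators, of
derived length at most $d$ and exponent at most $e$. Then an arbitrary hidden
subgroup of $G$ can be found by a quantum algorithm in time polynomial in the
$\mbox{input size}+\beta(G)+E(|\gamma_{c+1}(G/N)|)$.
\end{theorem}

\begin{proof}
Compute $K=\gamma_{c+1}(G)N$ by repeated normal closures. Then
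$K/N=\gamma_{c+1}(G/N)$, and Lemma~\ref{assemble} gives a transporter for this
group. Number $N$ by Lemma~\ref{numbering} with $b=1$, and number $K$ by pairs
from $K/N$ and $N$.

We apply Lemma~\ref{extension}, with the algorithm of Theorem~\ref{fimss} as
the transporter for $N$. The proofs of Lemmas~\ref{amplify},
\ref{stabilizer}, \ref{orbit} and~\ref{extension} only run this algorithm
forwards and backwards on states of the given action. The restriction on how
state registers are accessed is needed only for the transporter of $K/N$. We
therefore obtain a transporter for the coset action of $K$, within the stated
time bound.

The first and third stages in the proof of Theorem~\ref{commutator}, and the
construction of the states satisfying (\ref{hide}), use only this transporter
and the normality of $K$. It remains to compute $HK/K$ in $Q=G/K$, which is
nilpotent of class at most $c$. Section 3 provides a unique encoding of $Q$ and
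a section $\sigma:Q\to G$, and we factor $|Q|$ by Shor's algorithm. By
(\ref{hide}), the state
$$|Q|^{-1/2}\sum_{q\in Q}\ket q\ket{v(\sigma(q))}$$
has the form required in Theorem~\ref{imsa}, with $B=HK/K$. We have an
invertible circuit which prepares it to within an exponentially small $\delta$.
Composing this circuit with a rotation in the plane spanned by the two states
gives a unitary which prepares the state exactly, and which is within $\delta$
of our circuit in operator norm. The algorithm of Theorem~\ref{imsa} makes
polynomially many calls, so we may use our circuit in place of that unitary.
This gives $HK/K$.
\end{proof}

For $N=1$ and $c=1$ this is Theorem~\ref{commutator}. For $c=d=1$ and $e=2$ it
contains Theorem 13 of \cite{IMS}, in which $N$ is an elementary Abelian
2-group and $G/N$ is small or cyclic.

\end{document}
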